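\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cat}{\mathrm{cat}_0}
\newcommand{\Vo}{V^{\mathrm{odd}}}
\newcommand{\Ve}{V^{\mathrm{even}}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}

\title[Elliptic Spaces and Erd\H{o}s--Szekeres Products]{The Cohomology of Certain Elliptic Spaces and Erd\H{o}s--Szekeres Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an elliptic space whose minimal model has a homogeneous-length differential, and let $n$ be the rank of its rational homotopy. We prove that $\dim H^*(X;\Q)\geq \cat(X)\exp\big((\log n)^{4/3-o(1)}\big)$. A similar bound holds for nilmanifolds with positively graded Lie algebra. Both come from a superpolynomial lower bound in the problem of Erd\H{o}s and Szekeres on the maximum of $\prod|1-z^{a_i}|$ over the unit circle.
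\end{abstract}

\maketitle

\section{Introduction}

How little cohomology can a space have, given the size of its homotopy? Dixmier \cite{Dix} showed that the Betti numbers of an $n$-dimensional nilmanifold add up to at least $2n$. Lupton \cite{Lup} extended this to rationally elliptic spaces whose minimal model has a homogeneous-length differential. If the rational Hurewicz map of such a space $X$ is non-zero in an odd degree, then
\begin{equation}\label{eq:lupton}
\dim H^*(X;\Q)\geq 2\,\cat(X).
\end{equation}
He asked whether the few examples he found with equality are essentially the only ones, and for general conditions under which (\ref{eq:lupton}) can be substantially strengthened. Hilali's conjecture, that $\dim H^*(X;\Q)\geq\dim\pi_*(X)\otimes\Q$ for every elliptic $X$, asks for a linear bound of the same kind (see \cite{BFMM}, and \cite{Ama} for asymptotic questions).

In this paper we show that the growth is faster than any polynomial. Fix $\gamma<4/3$. Our main result, Theorem~\ref{thm:main}, replaces the constant $2$ in (\ref{eq:lupton}) by $\exp((\log n)^\gamma)$ as soon as $n=\dim\pi_*(X)\otimes\Q$ is large. No hypothesis on the Hurewicz map is needed. In particular, equality in (\ref{eq:lupton}) can occur only in bounded rank. Theorem~\ref{thm:weights} treats the larger class of elliptic spaces with positive weights, and Corollary~\ref{cor:nil} treats nilmanifolds.

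These results rest on a problem in analysis. Erd\H{o}s and Szekeres \cite{ES} asked in 1959 for the size of
$$f(n)=\min_{a_1,\dots,a_n\geq1}\ \max_{|z|=1}\ \prod_{i=1}^n|1-z^{a_i}|,$$
and proved that $f(n)\geq\sqrt{2n}$. Belov and Konyagin \cite{BK} showed that $\log f(n)=O((\log n)^4)$. The best general lower bound known to us is $2\sqrt n$, due to Tang \cite{Tang}; see \cite{BC} for special sets of exponents. Theorem~\ref{thm:product} gives
$$f(n)\geq\exp\big((\log n)^{4/3-o(1)}\big).$$
Its proof takes up most of Section~2. Section~3 contains examples, and says what our method leaves open.

\smallskip

\textsc{Sources of the Method:} The use of a weighted Euler characteristic to bound the cohomology of a graded nilpotent Lie algebra is due to Deninger and Singhof \cite{DS}. Step~1 of our proof uses a sieve from Bourgain's work on sum-free sets \cite{Bou} (see also \cite{BC}), and Bedert's idea \cite{Bed} of passing to small frequencies by way of dissociated sets. The test functions of Step~3 adapt those of McGehee, Pigno and Smith \cite{MPS}, with a gain for scattered frequencies in the spirit of Paley's inequality. What we add is to confine these test functions to sets so thin that many of their dilates can be used at once.

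\smallskip

We now fix notation and list the results that we quote. We refer to \cite{FHT} for minimal algebras $\Lambda V$; ours satisfy $V=V^{\geq2}$. Such an algebra is \emph{elliptic} if $V$ and $H^*(\Lambda V)$ have finite dimension. In that case, setting the odd generators to zero in $d\Vo$ gives generators of an ideal of finite codimension in $\Lambda\Ve$, so that $\dim\Vo\geq\dim\Ve$ \cite[\S32]{FHT}. The differential has \emph{homogeneous length} $l$ if $dV\subset\Lambda^lV$. For elliptic $\Lambda V$ we then have, by \cite[Th.~2.2]{Lup},
\begin{equation}\label{eq:cat}
\cat(\Lambda V)=\dim\Vo+(l-2)\dim\Ve .
\end{equation}

Integrals and norms $\|\cdot\|_q$ are taken over $\mathbb{R}/\Z$. We write $e(\theta)=\exp(2\pi i\theta)$, and $\|x\|$ for the distance from a real number $x$ to $\Z$. The notation $U\ll W$ means $U=O(W)$. Besides Mertens' estimates and Bernstein's inequality, we use the following.

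\begin{enumerate}
\item[(F1)] (Rudin \cite[\S4.5]{TV}.) Suppose $D\subset\Z$ is \emph{dissociated}, that is, has distinct subset sums. Then $\|\sum_{a\in D}\pm e(a\theta)\|_q\ll\sqrt{q|D|}$ for $q\geq2$.
\item[(F2)] (Balog--Szemer\'edi--Gowers and Pl\"unnecke \cite[\S\S2.5, 6.5]{TV}.) Let $K\geq2$. If $a+b=c+d$ has at least $|A'|^3/K$ solutions in a finite set $A'\subset\Z$, then some $A''\subset A'$ has $|A''|\geq K^{-O(1)}|A'|$ and $|3A''-2A''|\leq K^{O(1)}|A''|$.
\item[(F3)] (Sanders \cite[Th.~1.1]{San}.) If $A''\subset\Z$ is finite and $|A''+A''|\leq K|A''|$, with $K\geq2$, then $2A''-2A''$ contains a proper generalized arithmetic progression of dimension $O(\log^6K)$ and size at least $\exp(-O(\log^7K))|A''|$.
\item[(F4)] (Sieve bounds \cite[Chs.~6, 7]{IK}.) For points $\beta_i$ that are $1/M$-separated modulo $1$, we have $\sum_i|\sum_{k=0}^{M-1}c_ke(k\beta_i)|^2\leq2M\sum_k|c_k|^2$. For $x\geq Q\geq2$, there are $O(x/\log Q)$ integers in $[1,x]$ with no prime factor up to $Q$.
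\item[(F5)] (Jackson \cite[Ch.~III]{Zyg}.) A function on $\mathbb{R}/\Z$ with Lipschitz constant $M$ is uniformly within $O(M/N)$ of a trigonometric polynomial of degree less than $N$. The same holds for algebraic polynomials on $[-1,1]$.
\end{enumerate}

\section{Main Results}

We say that $\Lambda V$ has \emph{positive weights} if $V$ has a second grading $V=\oplus_{a\geq1}V_a$ whose additive extension to $\Lambda V$ is preserved by $d$. In this case set $m_a=\dim\Vo_a-\dim\Ve_a$. To any finitely supported sequence of integers $(m_a)_{a\geq1}$ we attach the function
\begin{equation}\label{eq:u}
u(\theta)=-\sum_a m_a\log|1-e(a\theta)|.
\end{equation}
Since $\int u=0$, we have $\sup(-u)\geq\|u\|_1/2$.

\begin{lemma}\label{lem:euler}
If $\Lambda V$ is elliptic and has positive weights, then $P(z)=\prod_a(1-z^a)^{m_a}$ is a polynomial, and
$$\dim H^*(\Lambda V)\geq\max_{|z|=1}|P(z)|\geq\exp(\|u\|_1/2).$$
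\end{lemma}

\begin{proof}
The part of $\Lambda V$ of weight $w$ is a finite-dimensional complex. Its Euler characteristic is the coefficient of $z^w$ in the power series $P$. So the absolute values of these coefficients add up to at most $\dim H^*(\Lambda V)$. Finally, $\log|P(e(\theta))|=-u(\theta)$.
\end{proof}

\begin{theorem}\label{thm:main}
For each $\gamma<4/3$ there is an $n_0$ with the following property. If $\Lambda V$ is an elliptic minimal algebra with homogeneous-length differential and $n=\dim V\geq n_0$, then
$$\dim H^*(\Lambda V)\geq\cat(\Lambda V)\,\exp\big((\log n)^\gamma\big).$$
\end{theorem}

\begin{theorem}\label{thm:product}
For each $\gamma<4/3$ there is an $n_0$ with the following property. If the $m_a$ are integers and $n=\sum_a|m_a|\geq n_0$, then the function (\ref{eq:u}) satisfies $\|u\|_1\geq2(\log n)^\gamma$. In particular, $f(n)\geq\exp((\log n)^\gamma)$ for $n\geq n_0$.
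\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Theorem~\ref{thm:product}]
Let $d$ have length $l$. Give a generator $v$ the weight $w(v)=(l-1)|v|-1\geq1$. Since $d$ raises degree by $1$ and length by $l-1$, it preserves weight. Generators of different degrees have different weights, so $\sum|m_a|=n$.

If $l\leq3$, then $\cat(\Lambda V)\leq n$ by (\ref{eq:cat}). The result follows from Lemma~\ref{lem:euler} and Theorem~\ref{thm:product}, applied with an exponent between $\max(1,\gamma)$ and $4/3$.

If $l\geq4$, put $\alpha=\pi/(2l-2)$ and $z=\exp(2i\alpha)$. Then $z^{w(v)}=(-1)^{|v|}z^{-1}$, so
$$|P(z)|=(2\cos\alpha)^{\dim\Vo}(2\sin\alpha)^{-\dim\Ve}.$$
Here $2\cos\alpha\geq\sqrt3$ and $2\sin\alpha\leq\min(1,\pi/(l-1))$. By (\ref{eq:cat}), the category is $n$ if $\Ve=0$, and is at most $(l-1)n$ otherwise. In both cases $|P(z)|\geq3^{n/4}\cat(\Lambda V)/(\pi n)$, which is more than we need.
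\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Put $\lambda=\log n$ and suppose that $n$ is large. We write $U\la W$ if $U\leq\lambda^CW$ for an absolute constant $C$. We may assume $\|u\|_1\ll\lambda^2$, and we must show that $\|u\|_1\geq\lambda^{4/3-o(1)}$.

Let $A$ be the support of $(m_a)$. We have, in $L^2$,
\begin{equation}\label{eq:series}
u(\theta)=\sum_{r\geq1}\frac{g(r\theta)}{r},\qquad\text{where}\quad g(\theta)=\sum_am_a\cos2\pi a\theta .
\end{equation}
The plan is to find a thin set on which $|g|$ has integral about $\lambda$ or more, and then to collect the contributions of many terms $g(b\theta)/b$ on disjoint sets.

\smallskip

\textbf{Step 1. Reductions:} Any part of the series (\ref{eq:series}) with $r>n^2$ has $L^2$ norm at most $1$, as we see by treating each $a$ separately. For a finite set $E$ of primes, let $u_E$ be the part in which $r$ has no prime factor in $E$. It arises from $u$ by applying the operator $F(\theta)\mapsto F(\theta)-F(p\theta)/p$ for each $p\in E$. Hence
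\begin{equation}\label{eq:sieve}
\|u_E\|_1\leq\|u\|_1\prod_{p\in E}(1+1/p)\ll\|u\|_1\log(2+|E|).
\end{equation}
Taking for $E$ the primes up to $n^2$, we obtain
\begin{equation}\label{eq:g}
\|g\|_1\ll\lambda^3,\qquad\text{and so}\qquad|m_a|\ll\lambda^3.
\end{equation}

Next we arrange that $\log a\la1$ for all $a\in A$. Let $x=(x_1,\dots,x_t)$ list a maximal dissociated subset of $A$. Pair $g$ with $\sum_i\mathrm{sign}(m_{x_i})e(x_i\theta)$, and use H\"older's inequality and (F1) with $q=\lambda$. This gives
$$t\ll\|g\|_1^{1-1/\lambda}\,n^{1/\lambda}\sqrt{\lambda t},$$
so $t\la1$. By maximality, each $a\in A$ is $k_a\cdot x$ for some $k_a\in\{0,\pm1\}^t$.

Consider the vectors $k\in\Z^t$ with entries at most $M=n^8$ in size, and call $k$ a relation if $k\cdot x=0$. By Cramer's rule, the subspace orthogonal to the relations has an integer basis with entries at most $(tM)^t$ in size. The other vectors $k$ cut out at most $(3M)^t$ proper hyperplanes in this subspace. Some combination $x'$ of the basis, with integer coefficients in $[0,(3M)^t]$, avoids them all. Thus $x'$ has exactly the same relations as $x$.

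Replace each $a$ by $a'=|k_a\cdot x'|$, keeping its coefficient $m_a$. The $a'$ are positive and distinct, and $\log a'\la1$. The old and new sums $\sum_{r\leq n^2}g(r\theta)/r$ are bounded by $n^2$, and have the same moments of order up to $n^6$. By (F5), applied to the absolute value function, their $L^1$ norms differ by $o(1)$. So $\|u\|_1$ changes by at most $3$. We work with the new sequence from now on; (\ref{eq:g}) holds for it too.

For an interval $I\subset(0,\infty)$, put $G_I=\sum_{a\in I}m_ae(a\theta)$, and call $\mu(I)=\sum_{a\in I}|m_a|$ the \emph{mass} of $I$. Convolving $g$ with a Dirichlet kernel shows that $\|G_I\|_1\la1$. If $\mu(I)>0$, then $\varphi_I=G_I/\mu(I)$ satisfies
\begin{equation}\label{eq:phi}
|\varphi_I|\leq1,\qquad\|\varphi_I\|_2^2\leq\|\varphi_I\|_1\la\frac1{\mu(I)},\qquad\int g\varphi_I\geq\frac12.
\end{equation}
The last inequality holds because the $m_a$ are integers.

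\smallskip

\textbf{Step 2. Where $\varphi_I$ is large:} Put $\varepsilon=\lambda^{-10}$ and $L=\lceil\exp(\lambda/(\log\lambda)^7)\rceil$. Let $I=[X,2X)$ have mass at least $\sqrt n$. We claim that \emph{the set where $|\varphi_I|>\varepsilon$ is covered by $\la1$ sets of the form}
\begin{equation}\label{eq:cover}
\{\theta:\|s\theta-\beta\|\leq L^{-4}\},\qquad s\in\Z,\quad1\leq s\leq4X/L^4,\quad0\leq\beta<1.
\end{equation}

Suppose $A'\subset A\cap I$ has mass at least $\varepsilon\mu(I)/2$, so that $|A'|\ga\mu(I)$. With $F=\sum_{a\in A'}\mathrm{sign}(m_a)e(-a\theta)$, we have
$$|A'|\leq\int G_IF\leq\|G_I\|_1^{1/2}\|G_I\|_2^{1/2}\|F\|_4\la\mu(I)^{1/4}\|F\|_4 .$$
So $a+b=c+d$ has at least $\|F\|_4^4\ga|A'|^3$ solutions in $A'$. Applying (F2) repeatedly, we split $A\cap I$ into a remainder of mass less than $\varepsilon\mu(I)/2$ and $\la1$ pieces $A''$, each with $|A''|\ga\mu(I)$ and $|3A''-2A''|\la|A''|$.

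Fix a piece. The longest side of the progression given by (F3) has length at least $\exp(c\lambda/(\log\lambda)^6)$, for an absolute $c>0$. So $2A''-2A''\subset[-2X,2X]$ contains an arithmetic progression with $L^4+1$ terms. Its step $s$ is at most $4X/L^4$, and $|A''+s\{-L^4,\dots,L^4\}|\la|A''|$. Partition $\Z$ into progressions of step $s$ and length $L^4$. It follows that $\la|A''|/L^4$ of them meet $A''$. Grouping terms accordingly gives
$$\Big|\sum_{a\in A''}m_ae(a\theta)\Big|\leq\Gamma(s\theta),\qquad\Gamma=\sum_\nu|F_\nu|,$$
where there are $\la|A''|/L^4$ polynomials $F_\nu$, each with frequencies in $[0,L^4)$. If the points $\beta_i$ are $L^{-4}$-separated, then Cauchy--Schwarz and (F4) give $\sum_i\Gamma(\beta_i)^2\la|A''|^2$. Hence a maximal $L^{-4}$-separated subset of $\{\Gamma>\varepsilon|A''|/2\}$ has $\la1$ points. Outside the corresponding sets (\ref{eq:cover}), the piece contributes at most $\varepsilon|A''|/2$ to $|G_I|$. Adding up the pieces and the remainder proves the claim.

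\smallskip

\textbf{Step 3. Test functions for $g$:} Put
$$\rho=\exp((\log\lambda)^3),\qquad J=\lfloor\lambda/(10\log\rho)\rfloor,\qquad S=\lambda^{2/3}.$$
For $1\leq j\leq J$, put $N_j=\rho^{4j}\sqrt n$. By (\ref{eq:g}), we can choose $Y_j\geq1$ so that $[Y_j,\infty)$ has mass between $N_j$ and $2N_j$. Of the intervals $[2^iY_j,2^{i+1}Y_j)$ with $i\geq0$, only $\la1$ meet $A$. Call such an interval \emph{heavy} (for $j$) if its mass is at least $N_j/\rho$, and \emph{light} otherwise. We define a function $\varphi_j$ and a number $\sigma_j$ in two cases.

If there are at most $S$ heavy intervals, call $j$ \emph{concentrated}. Let $I=[X_j,2X_j)$ be the interval of greatest mass, so that $\mu(I)\ga N_j$. Put $\varphi_j=\varphi_I$ and $\sigma_j=1$.

Otherwise call $j$ \emph{dispersed}. Put $q=\lceil(\log\lambda)^4\rceil$ and $k=\lfloor S/\log\lambda\rfloor$. Choose heavy intervals $I_i=[Z_i,2Z_i)$, $1\leq i\leq k$, with $Z_{i+1}\geq4qZ_i$. Put
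$$\varphi_j=(8qk)^{-1/2}\sum_i\varphi_{I_i},\qquad\sigma_j=\sqrt{k/(8q)}=\lambda^{1/3-o(1)}.$$
We need to know that $|\varphi_j|$ rarely exceeds $1$. Let $F=\varphi_{I_1}+\dots+\varphi_{I_i}$ and $\varphi=\varphi_{I_{i+1}}$. The function $y\mapsto\|F+y\varphi\|_{2q}^2$ has derivative zero at $0$, since $\int F^{q-1}\bar F^q\varphi=0$ by the separation of the frequencies. By H\"older's inequality, its second derivative is at most $2(2q-1)\|\varphi\|_{2q}^2$. So $\|F+\varphi\|_{2q}^2\leq\|F\|_{2q}^2+2q\|\varphi\|_{2q}^2$. By induction, $\|\varphi_j\|_{2q}\leq\frac12\max_i\|\varphi_{I_i}\|_{2q}$, and (\ref{eq:phi}) gives
$$\int(\log^+|\varphi_j|)^2\leq\int|\varphi_j|^{2q}\la4^{-q}\rho/N_j\leq1/(\rho^3N_j).$$

In both cases we have $\int g\varphi_j\geq\sigma_j/2$, $\|\varphi_j\|_\infty\leq\lambda$ and $\|\varphi_j\|_2^2\la\rho/N_j$. Let $h_j\in L^2$ be the function with non-negative frequencies, real mean, and real part
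$$\log^+|\varphi_j|+\sum_{i>j}|\varphi_i|.$$
Then $\|h_j\|_2\leq\sqrt2\,\|\mathrm{Re}\,h_j\|_2\la(\rho^3N_j)^{-1/2}$. Put $T_j=\varphi_j\exp(-h_j)$, so that $|T_j|\leq\min(1,|\varphi_j|)$. As $\min(1,y)\leq2(1-\exp(-y))$ for $y\geq0$, a telescoping sum gives
\begin{equation}\label{eq:bounded}
\sum_j|T_j|\leq2 .
\end{equation}
The frequencies of $T_j$ and $\varphi_j$ are at least $Y_j$, and $|T_j-\varphi_j|\leq|\varphi_jh_j|$. Therefore
$$\Big|\int g(T_j-\varphi_j)\Big|\leq\|G_{[Y_j,\infty)}\|_2\,\|\varphi_j\|_\infty\|h_j\|_2=o(1).$$
If $j$ is concentrated, then the frequencies of $T_j$ are at least $X_j$, and
\begin{equation}\label{eq:Tnorm}
\|T_j\|_1\leq\|\varphi_j\|_1\la1/N_j,\qquad\|T_j-\varphi_j\|_1\leq\|\varphi_j\|_2\|h_j\|_2\la1/(\rho N_j).
\end{equation}

Let $\mathcal S_j$ be the set of pairs $(s,\beta)$ that Step~2 provides for the intervals used in $\varphi_j$. Put $\mathcal S=\bigcup_j\mathcal S_j$ and $H=|\mathcal S|\la1$. Let $\eta$ be the function that is $1$ on $[0,\frac12]$, linear on $[\frac12,1]$ and $0$ on $[1,\infty)$. Define
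$$\psi_j(\theta)=\max_{(s,\beta)\in\mathcal S_j}\eta\big(L^3\|s\theta-\beta\|\big).$$
Where $\psi_j\neq1$, we have $|T_j|\leq\lambda\varepsilon$. So (\ref{eq:g}) gives
\begin{equation}\label{eq:gain}
\mathrm{Re}\int gT_j\psi_j\geq\sigma_j/3 .
\end{equation}

\smallskip

\textbf{Step 4. Cosets of prime order:} Put $B=L^{1/20}$. For each $(s,\beta)\in\mathcal S$, at most one rational with denominator at most $B^5$ lies within $2B/L$ of $\beta$. Let $E$ consist of the primes that divide the reduced denominator of such a rational, those that divide one of the $s$, and those up to $H\lambda^{10}$. Then $|E|\la1$.

For a prime $p\notin E$ and a positive integer $c\leq B$ prime to $p$, let $U(p,c)$ be the set of $\theta$ such that
\begin{equation}\label{eq:U}
\|c(b's\theta-\beta)\|\leq1/L
\end{equation}
for some $(s,\beta)\in\mathcal S$ and some positive integer $b'\leq B$ prime to $p$. We claim that \emph{if $p\leq B^3$, then $U(p,c)$ meets each coset of $\frac1p\Z/\Z$ in at most $H$ points.}

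If not, two points $\theta$ and $\theta+x/p$, with $p\nmid x$, satisfy (\ref{eq:U}) for the same pair $(s,\beta)$, with multipliers $b_1$ and $b_2$, say. Eliminating $\theta$ gives
$$\|t\beta-y/p\|\leq2B/L,\qquad t=c(b_1-b_2),\quad y=cb_1b_2sx .$$
Here $p\nmid y$ and $1/p>2B/L$, so $t\neq0$. Thus $\beta$ lies within $2B/L$ of a rational whose reduced denominator is a multiple of $p$, and is at most $p|t|\leq B^5$. This contradicts $p\notin E$, and proves the claim.

If instead $p>B^3$, then $b's\theta$ runs once through a coset as $\theta$ does. So $U(p,1)$ fills a proportion at most $HB(1/p+2/L)\leq3H/B^2$ of each coset. Now $g(r\theta)$ is constant on these cosets when $p\mid r$. Hence, for every $p\notin E$,
\begin{equation}\label{eq:tail}
\int_{U(p,1)}|g(r\theta)|\,d\theta\leq\Big(\frac Hp+\frac{3H}{B^2}\Big)\|g\|_1\qquad\text{if }p\mid r.
\end{equation}

\smallskip

\textbf{Step 5. Dilating the test functions:} For each $j$ we choose a set $\mathcal B_j$ of squarefree integers in $[1,B]$, with no prime factor in $E$, such that
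\begin{equation}\label{eq:many}
\sigma_j\sum_{b\in\mathcal B_j}\frac1b\geq\lambda^{1/3-o(1)}.
\end{equation}
If $j$ is dispersed, take $\mathcal B_j=\{1\}$.

Suppose $j$ is concentrated. Put $k_0=\lceil4\log\lambda\rceil$ and $Q=\exp(C_1S)$, with $C_1$ a large absolute constant. Let $\mathcal P$ be the set of primes in $(Q,B^{1/k_0}]$ that are not in $E$. Let $\mathcal B_j$ consist of the products $b$ of at most $k_0$ distinct primes of $\mathcal P$ such that
\begin{equation}\label{eq:avoid}
\text{no divisor $v>1$ of $b$ lies in $[Z/(4X_j),\,4Z/X_j]$, for any heavy $[Z,2Z)$.}
\end{equation}
To check (\ref{eq:many}), choose a squarefree product $b$ of primes of $\mathcal P$ with probability proportional to $1/b$. A given $v$ divides $b$ with probability at most $1/v$. The expected number of prime factors is at most $\log\lambda$, so there are more than $k_0$ with probability at most $1/4$. By (F4), condition (\ref{eq:avoid}) fails with probability $O(S/\log Q)$, which is at most $1/4$ for large $C_1$. Therefore
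$$\sum_{b\in\mathcal B_j}\frac1b\geq\frac12\prod_{p\in\mathcal P}\Big(1+\frac1p\Big)\gg\frac{\log B}{k_0S}=\lambda^{1/3-o(1)}.$$

We now cut down the dilates $(T_j\psi_j)(b\theta)$ so that they do not overlap. For $b=1$ no cut is needed, and we put $\Psi_{j,1}=T_j\psi_j$. Let $b\in\mathcal B_j$ with $b>1$, so that $j$ is concentrated. Call $(s,\beta)\in\mathcal S$ \emph{slow} (for $j$) if $s\leq X_j/L^2$, and \emph{fast} otherwise. Let $R_j$ be the set of $\theta$ with $\|b's\theta-\beta\|\leq L^{-3}$ for some fast pair and some positive integer $b'\leq B$. For each prime $p\mid b$, put
$$\chi_p(\theta)=1-\max\eta\big(L\,\|(b/p)(b's\theta-\beta)\|\big).$$
The maximum is over slow pairs and positive integers $b'\leq B$ prime to $p$; it is $0$ if there are no slow pairs. Define
$$W_{j,b}(\theta)=\psi_j(b\theta)\prod_{p\mid b}\chi_p(\theta),\qquad\Psi_{j,b}(\theta)=T_j(b\theta)\,W_{j,b}(\theta)\,\big(1-1_{R_j}(\theta)\big).$$
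We record three properties of these functions.

First, $\Psi_{j,b}$ and $\Psi_{j',b'}$ have disjoint supports if $b\neq b'$. Indeed, we may suppose that some prime $p$ divides $b$ but not $b'$. If $\Psi_{j',b'}(\theta)\neq0$, then $\|b's\theta-\beta\|\leq L^{-3}$ for some pair. Then $\chi_p(\theta)=0$ if this pair is slow for $j$, and $\theta\in R_j$ if it is fast. So (\ref{eq:bounded}) gives
\begin{equation}\label{eq:Psi}
\sum_{j,b}|\Psi_{j,b}|\leq2 .
\end{equation}

Second, $W_{j,b}$ has Lipschitz constant $\la B^2X_j/L$. This follows from the bound on $s$ in (\ref{eq:cover}) and the definition of a slow pair. Hence (F5) gives
\begin{equation}\label{eq:smooth}
\Big|\int F\,W_{j,b}\Big|\la\|F\|_1B^2/L\quad\text{if $F$ has no frequency in $(-X_j/2,X_j/2)$.}
\end{equation}

Third, identify a coset of $\frac1b\Z/\Z$ with $\prod_{p\mid b}\frac1p\Z/\Z$. On this coset $\chi_p$ depends only on the $p$-th coordinate, because it is a function of $(b/p)\theta$. It equals $1$ outside $U(p,b/p)$, hence for all but at most $H$ values of that coordinate. So the mean of $\prod\chi_p$ over the coset lies between $1-k_0H/Q$ and $1$. The mean of $e(ra\theta)\prod\chi_p$ also factors over the primes, and the factor at $p$ has size at most $H/p$ when $p\nmid ra$. Thus, if $b=rv$ and $F\in L^1$, then
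\begin{equation}\label{eq:coeff}
\Big|\int e(\pm ra\theta)F(b\theta)W_{j,b}(\theta)\,d\theta\Big|\leq\kappa(v,a)\|F\|_1,\qquad\kappa(v,a)=\prod_{p\mid v,\ p\nmid a}\frac Hp .
\end{equation}
Each $a\in A$ has $\omega(a)\la1$ prime factors. Summing over the products $v$ of at most $k_0$ distinct primes of $\mathcal P$, we get
\begin{equation}\label{eq:kappa}
\sum_v\kappa(v,a)\leq\big(1+\omega(a)+H\log\lambda\big)^{k_0}\leq\rho^{1/2}.
\end{equation}

\smallskip

\textbf{Step 6. Testing $u_E$:} Put $\Psi=\sum_{j,b}\Psi_{j,b}$. By (\ref{eq:Psi}) and the first remark of Step~1,
$$\int u_E\Psi=\sum_r\sum_{j,b}\frac1r\int g(r\theta)\Psi_{j,b}(\theta)\,d\theta+O(1),$$
where $r$ runs over the integers up to $n^2$ with no prime factor in $E$. These include all divisors of each $b$.

\emph{The terms with $r\nmid b$.} Either $p^2\mid r$ for some prime $p\notin E$, or some such $p$ divides $r$ but not $b$. In the second case $\Psi_{j,b}$ is supported in $U(p,1)$. By (\ref{eq:Psi}), (\ref{eq:tail}) and (\ref{eq:g}), these terms contribute
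$$\ll\lambda\|g\|_1\sum_{H\lambda^{10}<p\leq n^2}\frac1p\Big(\frac Hp+\frac H{B^2}\Big)=o(1).$$

\emph{Removing $R_j$.} In the terms with $r\mid b$ and $b>1$, we may drop the factor $1-1_{R_j}$. To see this, let $F$ be a trigonometric polynomial of degree at most $D$, and let $t\geq1$ be an integer. On an arc of length $1/t$, the maximum of $|F|$ is at most the integral of $t|F|+|F'|$ over the arc. So Bernstein's inequality gives
$$\int_{\|t\theta-\beta\|\leq\delta}|F|\ll\delta\,(1+D/t)\|F\|_1 .$$
For $D=2BX_j$, the definition of a fast pair now gives $\int_{R_j}|F|\la\|F\|_1B^2/L$. Write
$$g=g_{\mathrm{low}}+g_{\mathrm{light}}+g_{\mathrm{heavy}},$$
according as $a$ lies below $Y_j$, in a light interval, or in a heavy one. Then $\|g_{\mathrm{low}}\|_1\la1$, and
$$|g(r\theta)T_j(b\theta)|\leq|g_{\mathrm{low}}(r\theta)|+2N_j|\varphi_j(b\theta)|.$$
So each integral changes by $\la B^2/L$. There are at most $\lambda B^2$ triples $(j,b,r)$, and the total change is $o(1)$.

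\emph{The terms with $b=rv$ and $v>1$.} We split $g(r\theta)T_j(b\theta)$ into four parts:
\begin{align*}
&g_{\mathrm{low}}(r\theta)T_j(b\theta),&&g_{\mathrm{heavy}}(r\theta)\varphi_j(b\theta),\\
&g_{\mathrm{light}}(r\theta)T_j(b\theta),&&g_{\mathrm{heavy}}(r\theta)(T_j-\varphi_j)(b\theta).
\end{align*}
The first two have $L^1$ norm $\la1$, and no frequency in $(-X_j/2,X_j/2)$. For the first, this is because its frequencies are at least $bX_j-rY_j\geq X_j$. The frequencies of the second are $r(va'\pm a)$, with $a'\in[X_j,2X_j)$ and $a$ in a heavy interval, and (\ref{eq:avoid}) makes $va'$ and $a$ differ by a factor of at least $2$. By (\ref{eq:smooth}), these two parts contribute $o(1)$ in all.

The light intervals have total mass $\la N_j/\rho$, and the heavy ones have total mass at most $2N_j$. We apply (\ref{eq:coeff}) to each $a$, and use (\ref{eq:Tnorm}) and (\ref{eq:kappa}). The last two parts then contribute
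$$\la J\sum_{r\leq B}\frac1r\cdot\frac{\rho^{1/2}}{\rho}\la\rho^{-1/2},$$
which is again $o(1)$.

\emph{The terms with $r=b$.} Averaging over cosets of $\frac1b\Z/\Z$ shows that the term for $(j,b)$ equals
$$\frac1b\Big(\int gT_j\psi_j+O\big(\|g\|_1k_0H/Q\big)\Big).$$
By (\ref{eq:gain}), its real part is at least $\sigma_j/(4b)$.

Combining these estimates with (\ref{eq:Psi}) and (\ref{eq:many}), we obtain
$$2\|u_E\|_1\geq\mathrm{Re}\int u_E\Psi\geq J\lambda^{1/3-o(1)}-O(1)=\lambda^{4/3-o(1)}.$$
Finally, $\|u_E\|_1\ll\|u\|_1\log\lambda$ by (\ref{eq:sieve}). This completes the proof.
\end{proof}

If the differential is not of homogeneous length, odd and even generators may share a weight and cancel in $P$. Ellipticity limits this cancellation.

\begin{theorem}\label{thm:weights}
Let $\Lambda V$ be a non-trivial elliptic minimal algebra with positive weights. Suppose that the weights of $\Vo$ meet exactly $D$ of the intervals $[2^i,2^{i+1})$, and set
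$$\nu=\max\big(\dim\Vo-\dim\Ve,\ (\dim\Vo)/D\big).$$
For each $\gamma<4/3$, we have $\dim H^*(\Lambda V)\geq\exp((\log\nu)^\gamma)$ once $\nu$ exceeds a constant depending only on $\gamma$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:euler} and Theorem~\ref{thm:product}, it is enough to show that $n=\sum|m_a|\geq\nu$. Clearly $n\geq\sum m_a=\dim\Vo-\dim\Ve$.

Given $w$, set to zero all odd generators, and the even generators of weight less than $w$. The image of $d\Vo$ then generates an ideal of finite codimension in the polynomial ring on $\Ve_{\geq w}$. By minimality, only generators of weight at least $2w$ contribute to it. So $\dim\Vo_{\geq2w}\geq\dim\Ve_{\geq w}$, by Krull's height theorem. The number of odd generators with weight in $[w,2w)$ is therefore at most
$$\dim\Vo_{\geq w}-\dim\Ve_{\geq w}=\sum_{a\geq w}m_a\leq n.$$
Hence $\dim\Vo\leq Dn$.
\end{proof}

Taking $\gamma=5/4$, we see that Hilali's inequality holds for these algebras whenever $\dim V$ is large and $\nu\geq\exp((\log\dim V)^{4/5})$. This threshold grows more slowly than any positive power of $\dim V$.

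\begin{corollary}\label{cor:nil}
Let $\gamma<4/3$, and let $n$ be large in terms of $\gamma$. If $X$ is an $n$-dimensional nilmanifold whose Lie algebra admits a grading by positive integers, then $\dim H^*(X;\Q)\geq\exp((\log n)^\gamma)$.
\end{corollary}

\begin{proof}
By Nomizu's theorem \cite{Nom}, the real cohomology of $X$ is that of the Chevalley--Eilenberg complex. This is an exterior algebra on $n$ generators of positive weight. The proof of Lemma~\ref{lem:euler} applies to it, and bounds its cohomology below by $f(n)$.
\end{proof}

\section{Examples and Comments}

By Kostant's theorem \cite{Kos}, the total Betti number of the nilradical of a Borel subalgebra is the order of the Weyl group. Give degree $2h+1$ to each generator dual to a root of height $h$. The Chevalley--Eilenberg complex then becomes a simply connected elliptic minimal algebra, with $l=2$ and $\cat(\Lambda V)=\dim V$. This gives the following two examples.

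\begin{example}
The root systems $A_1\times A_1$, $A_2$, $B_2$ and $G_2$ give equality in (\ref{eq:lupton}), with $\dim V=2$, $3$, $4$ and $6$. Theorem~\ref{thm:main} shows that such examples cannot continue into arbitrarily high rank. Our $n_0$ is far too large to yield a list of them.
\end{example}

\begin{example}
The root system $A_{k-1}$ gives $n=\dim V=k(k-1)/2$ and
$$\dim H^*(\Lambda V)=k!=\exp(O(\sqrt n\log n)).$$
So the least possible dimension of the cohomology in Theorem~\ref{thm:main}, or in Corollary~\ref{cor:nil}, grows faster than every polynomial in $n$ and more slowly than every exponential.
\end{example}

We do not expect the exponent $4/3$ to be optimal. It comes from balancing the gain $\sqrt S$ of a dispersed index against the gain $\lambda/S$ of a concentrated one. By \cite{BK}, however, it cannot be raised beyond $4$ in Theorem~\ref{thm:product}. To approach the growth in the last example, one would need information about $\Lambda V$ that a general product $P$ does not carry.

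Weights are essential to our argument. It does not prove Hilali's conjecture in general, and it says nothing about a nilpotent Lie algebra that has no non-trivial grading.

\begin{question}
Does the least total Betti number of an arbitrary $n$-dimensional nilmanifold grow faster than every polynomial in $n$?
\end{question}

\end{document}
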